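\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\dd}{{\rm d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Zeroes of Hecke cusp forms on small scales]{Zeroes of Hecke cusp forms on small scales and isolated Fourier coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zeroes of holomorphic Hecke cusp forms of large weight $k$ for ${\rm SL}_2(\bZ)$. We show, unconditionally and for every form, that they are equidistributed in disks of radius $(\log k)^{-1+o(1)}$. The theorem of Lester, Matom\"aki and Radziwi{\l}{\l} gave the exponent $0.00057\ldots$ in place of $1$. High in the cusp, we reach hyperbolic radii which are negative powers of $k$.

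The proof makes no use of quantum unique ergodicity. We regard the form as a power series with smooth coefficients and arithmetic multipliers, and bound it from below on a dense set of points by constructing Fourier coefficients which dominate all their neighbours.
\end{abstract}

\maketitle

\section{Introduction and main results}

This work is concerned with the following question: {\em on how small a scale do the zeroes of a Hecke cusp form of large weight follow the hyperbolic area?}

A modular form of weight $k$ has about $k/12$ zeroes on the modular surface, and in general they obey no law. The zeroes of the Eisenstein series lie on an arc (Rankin--Swinnerton-Dyer~\cite{RSD}), and those of a power of the discriminant sit at the cusp. Hecke cusp forms behave differently. Adapting an argument of Nonnenmacher--Voros~\cite{NV} and Shiffman--Zelditch~\cite{SZ}, Rudnick~\cite{Rudnick} showed that their zeroes are equidistributed as $k\to\infty$, provided that their mass is. Equidistribution of mass, or quantum unique ergodicity, was then proven by Holowinsky and Soundararajan~\cite{HS}.

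\medskip
One expects the zeroes to remain equidistributed in disks of radius $k^{-1/2+\ep}$. Lester, Matom\"aki and Radziwi{\l}{\l}~\cite{LMR} proved equidistribution in disks which stay in a fixed compact set and have radius
\begin{equation}\label{eq:LMR}
r\ge (\log k)^{-\delta/2+\ep}, \qquad
\delta=\tfrac17\bigl(\tfrac{31}2-4\sqrt{15}\,\bigr)=0.00115\ldots\,.
\end{equation}
Under the generalized Lindel\"of hypothesis, they reached $r\ge k^{-1/8+\ep}$. The exponent in~\eqref{eq:LMR} is inherited from an effective form of mass equidistribution. The rate in the latter was refined in~\cite{Watt}, but it is still a small power of $\log k$, and we know of no unconditional result on zeroes, valid for every form, which goes beyond such a power. A different regime, at heights above $\sqrt{k\log k}$, was studied by Ghosh--Sarnak~\cite{GS}, Matom\"aki~\cite{Mat} and in~\cite{LMR}; see J\"a\"asaari~\cite{Jaa} for recent work on its half-integral weight counterpart.

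\medskip
Our starting point is the work of Benatar, Borichev and Sodin~\cite{BBS} on entire functions $\sum\xi(n)a(n)z^n$ with smooth $a$. They compare such a function with its smoothed maximal term. To obtain local equidistribution of zeroes, they need only a crude lower bound at one point of each small disk, and they find such a point by averaging over a short arc.

We carry this scheme over to cusp forms, with the Hecke eigenvalues as multipliers. In~\cite{BBS}, the average is evaluated by means of the binary correlations of $\xi$. For Hecke eigenvalues, that would lead back to the sums which govern mass equidistribution. We avoid them by showing that a single well-chosen coefficient is enough. This raises the exponent in~\eqref{eq:LMR} to $1-o(1)$.

\subsection{Hecke cusp forms as power series}
Put $\kappa=(k-1)/2$. Throughout,
\[
f(z)=\sum_{n\ge1}\lambda(n)\,n^{\kappa}e(nz),\qquad z=x+{\rm i}y\in\bH,
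\]
is a Hecke cusp form of weight $k$ for ${\rm SL}_2(\bZ)$, with $\lambda(1)=1$. The sequence $\lambda$ is real and multiplicative, and it satisfies the Hecke relation and Deligne's bound~\cite{Deligne}:
\begin{equation}\label{eq:Hecke}
\lambda(p^2)=\lambda(p)^2-1,\qquad |\lambda(n)|\le\tau(n).
\end{equation}
Here $p$ is a prime and $\tau$ is the divisor function. The proof of our main theorem uses no other property of $f$.

\subsection{The reference measure $\gamma$}
The smoothed maximal term of the series is
\[
\mu(y)=\max_{t>0}\,t^\kappa e^{-2\pi ty}=(\nu/e)^\kappa,
\qquad \nu=\nu(y)=\frac{\kappa}{2\pi y}\,,
\]
and the maximum is attained at the central index $t=\nu$. The Riesz measure of the subharmonic function $z\mapsto\log\mu(y)$ is a multiple of the hyperbolic area:
\[
\gamma=\frac1{2\pi}\,\Delta\log\mu=\frac{k-1}{4\pi}\,\frac{\dd x\,\dd y}{y^2}\,.
\]
It gives mass $(k-1)/12$ to a fundamental domain. We compare it with the measure $n_f$, which counts the zeroes of $f$ in $\bH$ with their multiplicities.

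\subsection{$(\gamma,\rho)$-equidistribution}
The following notion is adapted from~\cite{BBS}. By $E_{+\rho}$ we denote the open {\em Euclidean} $\rho$-neighbourhood of a set $E$.

\begin{definition}
The zeroes of $f$ are $(\gamma,\rho)$-equidistributed in a strip $\Pi\subset\bH$ if, for every compact set $K\subset\Pi$,
\[
|n_f(K)-\gamma(K)|\lesssim\gamma\bigl((\partial K)_{+2\rho}\bigr),
\]
with an absolute implied constant.
\end{definition}

At height $y$, the gauge $\rho$ corresponds to the hyperbolic scale $\rho/y$.

\subsection{Main results}
The statements marked with a letter are special cases of Theorems~\ref{thm:main} and~\ref{thm:cor}, which are proven in Section~\ref{sect:end}.

\subsubsection{Every Hecke cusp form}
\mbox{}

\medskip\noindent{\bf Theorem~\ref{thm:main}a.}
{\em There exist absolute constants $c,C_0>0$ such that, for all sufficiently large $k$, the zeroes of every Hecke cusp form of weight $k$ are $(\gamma,\rho)$-equidistributed in the strip $\{\frac12\le y\le k^c\}$, with}
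\[
\rho=C_0\,\frac{(\log\log k)^3}{\log k}\,.
\]

Here are four consequences.

\medskip\noindent{\bf Theorem~\ref{thm:cor}a.}
{\em Let $c$, $k$, $f$ and $\rho$ be as in Theorem~\ref{thm:main}a.

\smallskip\noindent{\rm(i)} Let $\mathcal B$ be a closed hyperbolic disk of radius $r\le\frac12$, centered at a point of height $y_0\in[\frac{\sqrt3}2,\frac12k^c]$. Then
\[
n_f(\mathcal B)=\gamma(\mathcal B)+O\Bigl(k\,\frac{\rho}{y_0}\Bigl(r+\frac{\rho}{y_0}\Bigr)\Bigr).
\]

\noindent{\rm(ii)} For every closed interval $I\subset[-\frac12,\frac12]$ and every $1\le Y\le k^{c/2}$,
\[
n_f\bigl(\{x\in I,\ y\ge Y\}\bigr)=\frac{k-1}{4\pi Y}\,\bigl(|I|+O(\rho)\bigr).
\]

\noindent{\rm(iii)} For every fixed $C^2$-function $\varphi$ with compact support in $\{y\ge\frac12\}$,
\[
\int\varphi\,\dd n_f=\int\varphi\,\dd\gamma+O_\varphi(k\rho^2).
\]

\noindent{\rm(iv)} Every zero of $f$ in $\bH$ has multiplicity $O(k\rho^2)$.}

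\medskip
Since $\gamma(\mathcal B)\simeq kr^2$, part~(i) is an asymptotic formula whenever $ry_0/\rho\to\infty$. For bounded $y_0$ it replaces~\eqref{eq:LMR} by $r\ge(\log k)^{-1+\ep}$, and for $y_0=k^{\alpha}$, $0<\alpha<c$, it applies to $r=k^{-\alpha}$. In parts~(iii) and~(iv), the bound is $k(\log k)^{-2+o(1)}$.

\subsubsection{Forms with a large eigenvalue}
One large Hecke eigenvalue is enough to lower the scale further. Set
\[
\Lambda_f=\max\bigl\{|\lambda(m)|\colon 1\le m\le k^{1/10}\bigr\}.
\]

\noindent{\bf Theorem~\ref{thm:main}b.}
{\em If $\Lambda_f\ge(\log k)^{803}$, then Theorems~\ref{thm:main}a and~\ref{thm:cor}a hold with $\rho=(\log k)^{802}/\Lambda_f$.}

\medskip
For instance, fix $\eta>0$, and suppose that $|\lambda(p)|\ge1+\eta$ for at least $\eta\log k/\log\log k$ primes $p\le(\log k)^{1/\eta}$. Multiplying $\lfloor\eta\log k/(10\log\log k)\rfloor$ of these primes, we get $\rho\le k^{-c(\eta)/\log\log k}$ with $c(\eta)>0$.

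\subsubsection{What remains open}
We do not reach the conjectured scale $k^{-1/2+\ep}$, nor, in a fixed compact set, any fixed negative power of $k$. For an arbitrary form, our construction prescribes about $1/\rho$ congruences on an integer of size $k$, and so it stops near $\rho=1/\log k$.

\subsection*{Notation}
\begin{itemize}
\item $e(t)=e^{2\pi{\rm i}t}$, and $\widehat g(j)=\int g(t)e(jt)\,\dd t$.
\item $\ell=\log k$, and $\ell_2=\log\log k$.
\item $F(z)=f(z)/\mu(y)$ is the normalized form, and $u=\log|F|$.
\item $D(z,\rho)$ is an open Euclidean disk, and $\dd A$ is the Euclidean area.
\item $\tau_M(n)$ is the number of divisors of $n$ which are coprime to $M$.
\item $\lambda(n)=0$ for $n\le0$.
\item $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\le CY$ with an absolute constant $C$, and $X\simeq Y$ means that $X\lesssim Y\lesssim X$.
\item The weight $k$ always exceeds a sufficiently large absolute constant.
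\end{itemize}

\section{The reader's guide}

The difference $n_f-\gamma$ equals $(2\pi)^{-1}\Delta u$, and Deligne's bound gives $u\le3\log k$. In Section~\ref{sect:subh} we show that the zeroes are $(\gamma,\rho)$-equidistributed as soon as every disk of radius $\rho$ contains one point with $u\ge-3$. This is far less than equidistribution of mass, since at bounded height the mean square of $F$ has size about $k^{1/2}$.

\medskip
In Section~\ref{sect:filter} we look for such a point on the horocycle whose central index is an integer $n$. Averaging $F(z)e(-nx)$ over an arc of length $\rho$, we get $\lambda(n)$ plus a weighted sum of about $1/\rho$ neighbouring coefficients. We call $n$ isolated if $\lambda(n)$ dominates this sum. Then $F$ is bounded from below at some point of {\em every} arc of length $\rho$ on that horocycle. It remains to find isolated integers in short intervals of the range $n\le k$, where almost nothing is known about the individual numbers $\lambda(n)$.

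\medskip
In Section~\ref{sect:AP} we produce integers $n$ in a given short interval and a given square residue class, such that $\lambda(n)$ is not small and the neighbours of $n$ have few divisors. They are built from $p^2$ or from $pp'$. The observation that $\lambda(p)$ and $\lambda(p^2)$ cannot both be small is classical; it was applied to zeroes high in the cusp in~\cite{GS,Mat}.

\medskip
Section~\ref{sect:isol} contains the main construction, which rests on a dichotomy. If many small primes have $|\lambda(p)|\ge\frac54$, we put them into $n$ and make $\lambda(n)$ large. Otherwise, for nearly every small prime, one of $|\lambda(p)|$, $|\lambda(p^2)|$ is at most $\frac23$. We then use the Chinese remainder theorem to put many such prime powers into each neighbour of $n$. This step is modelled on the classical construction of long gaps between primes. For a fixed form and large $n$, congruences were used to control consecutive Hecke eigenvalues by Bilu, Deshouillers, Gun and Luca~\cite{BDGL}.

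\section{A subharmonic lemma}\label{sect:subh}

The next statement is a half-plane version of the subharmonic lemma of~\cite[Section~3]{BBS}. Since our gauge is constant, the proof is short.

\begin{proposition}\label{prop:subh}
Let $0<\rho\le\frac1{50}$ and $Y\ge1$ satisfy $k\rho^2\ge Y^2\log k$. Suppose that
\begin{equation}\label{eq:upper}
u\le3\log k\quad\text{on }\{y\ge\tfrac14\},
\end{equation}
and that
\begin{equation}\label{eq:lower}
\sup_{D(z,\rho)}u>-3\quad\text{whenever }\tfrac13\le\im z\le2Y.
\end{equation}
Then the zeroes of $f$ are $(\gamma,\rho)$-equidistributed in $\{\frac12\le y\le Y\}$.
\end{proposition}

\subsection{$L^1$-bound for $u$}

\begin{lemma}\label{lem:L1}
Under the assumptions of Proposition~\ref{prop:subh}, for every Borel set $E\subset\{\frac25\le y\le\frac32Y\}$,
\[
\int_E|u|\,\dd A\lesssim\rho^2\,\gamma(E_{+\rho}).
\]
\end{lemma}

\begin{proof}
Fix $z$ with $\frac13\le\im z\le2Y$. Choose $\zeta\in D(z,\rho)$ with $u(\zeta)>-3$, and let $D=D(\zeta,2\rho)$. Then $D\supset D(z,\rho)$, and on $D$ we have $y\ge\max(\frac14,\frac12\im z)$. Hence
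\[
\Delta u\ge-\kappa/y^2\ge-a\quad\text{on }D,\qquad a=4\kappa/(\im z)^2,
\]
so the function $u+\frac a4|\cdot-\zeta|^2$ is subharmonic in $D$. By the mean value inequality, the average of $u$ over $D$ is at least $-3-\frac12a\rho^2$. Writing $|u|=2u_+-u$ and using~\eqref{eq:upper}, we find that the average of $|u|$ over $D$ is at most
\[
6\log k+3+\tfrac12a\rho^2\lesssim k\rho^2/(\im z)^2 .
\]
Thus $\int_{D(z,\rho)}|u|\,\dd A\lesssim k\rho^4/(\im z)^2$. This applies to every $z\in E_{+\rho}$, and by Fubini's theorem,
\[
\pi\rho^2\int_E|u|\,\dd A\le\int_{E_{+\rho}}\Bigl(\int_{D(z,\rho)}|u|\,\dd A\Bigr)\dd A(z)
\lesssim\rho^4\,\gamma(E_{+\rho}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:subh}}
Let $K\subset\{\frac12\le y\le Y\}$ be compact, and put $E=(\partial K)_{+\rho}$. Take a smooth probability density supported in $D(0,\rho/4)$ whose Laplacian has $L^1$-norm $O(\rho^{-2})$. Convolve it with the indicator functions of $K_{+\rho/4}$ and of $\{z\colon D(z,\rho/4)\subset K\}$. This gives smooth functions $\varphi_+$ and $\varphi_-$ such that
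\[
0\le\varphi_-\le{\bf1}_K\le\varphi_+\le1,\qquad|\Delta\varphi_\pm|\lesssim\rho^{-2}.
\]
Outside $E$, we have $\varphi_\pm={\bf1}_K$ and $\Delta\varphi_\pm=0$. By Lemma~\ref{lem:L1},
\[
\Bigl|\int\varphi_\pm\,\dd(n_f-\gamma)\Bigr|=\frac1{2\pi}\Bigl|\int u\,\Delta\varphi_\pm\,\dd A\Bigr|
\lesssim\rho^{-2}\int_E|u|\,\dd A\lesssim\gamma(E_{+\rho}).
\]
Moreover, $\int\varphi_\pm\,\dd\gamma$ differs from $\gamma(K)$ by at most $\gamma(E)$. Since $n_f(K)$ lies between $\int\varphi_-\,\dd n_f$ and $\int\varphi_+\,\dd n_f$, and $E_{+\rho}\subset(\partial K)_{+2\rho}$, the proposition follows.\hfill$\Box$

\section{From the cusp form to its coefficients}\label{sect:filter}

We have
\begin{equation}\label{eq:F}
F(z)=\sum_{n\ge1}\lambda(n)\,\mathcal E_y(n)\,e(nx),\qquad
\mathcal E_y(n)=\exp\Bigl[-\kappa\Bigl(\frac n\nu-1-\log\frac n\nu\Bigr)\Bigr].
\end{equation}
The cut-off satisfies $0<\mathcal E_y(n)\le1$, with equality on the right when $n=\nu(y)$.

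\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
Estimate~\eqref{eq:upper} holds.
\end{lemma}

\begin{proof}
Let $y\ge\frac14$, so that $\nu\le k$. For $t\ge4$ we have $t-1-\log t\ge t/4$. Hence, for $n\ge4\nu$,
\[
\mathcal E_y(n)\le e^{-\kappa n/(4\nu)}=e^{-\pi ny/2}\le e^{-\pi n/8}.
\]
Since $|\lambda(n)|\le n$, we get $|F|\le\sum_{n\le4k}n+O(1)\le k^3$.
\end{proof}

\subsection{Averaging over a short arc}
Let $k^{-1/4}\le\rho\le1$, and set
\begin{equation}\label{eq:param}
w=\lceil2000\,\ell_2\rceil,\qquad v=\lceil3\ell\rceil,\qquad L=3w/\rho,\qquad J=3v/\rho .
\end{equation}
Note that $1\le L\le J\le10\ell/\rho\le k^{1/2}$.

For a positive integer $s$, let $g_s$ be the $s$-fold convolution of the uniform probability density on $[-\rho/(4s),\rho/(4s)]$. It is supported in $[-\rho/4,\rho/4]$, and
\[
|\widehat g_s(j)|=\Bigl|\frac{\sin(\pi\rho j/(2s))}{\pi\rho j/(2s)}\Bigr|^s
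\le\min\Bigl\{1,\Bigl(\frac s{\rho|j|}\Bigr)^s\Bigr\}.
\]
Thus $g=g_w*g_v$ is a probability density supported in $[-\rho/2,\rho/2]$, and
\begin{equation}\label{eq:ghat}
|\widehat g(j)|\le
\begin{cases}
1&\text{for all }j,\\
3^{-w}&\text{for }|j|>L,\\
3^{-v}(J/|j|)^v&\text{for }|j|>J.
\end{cases}
\end{equation}

\begin{definition}
A positive integer $n$ is $\rho$-isolated if
\[
|\lambda(n)|-\sum_{0<|j|\le J}|\lambda(n+j)|\,|\widehat g(j)|\ge\frac15\,.
\]
\end{definition}

\begin{proposition}\label{prop:filter}
Let $n\le2k$ be $\rho$-isolated, and let $y=\kappa/(2\pi n)$. Then, for every real $x$,
\[
\max_{|t|\le\rho/2}|F(x+t+{\rm i}y)|\ge\frac18\,.
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:F},
\[
\int F(x+t+{\rm i}y)\,e(-n(x+t))\,g(t)\,\dd t
=\sum_{j>-n}\lambda(n+j)\,\mathcal E_y(n+j)\,e(jx)\,\widehat g(j).
\]
Since $\nu(y)=n$, the term with $j=0$ equals $\lambda(n)$. Therefore the terms with $|j|\le J$ have a sum of modulus at least $\frac15$. For the other terms, we use $|\lambda(n+j)|\le3k|j|$ and~\eqref{eq:ghat}. Their contribution is
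\[
\lesssim3^{-v}k\sum_{j>J}j\,(J/j)^3\lesssim3^{-v}kJ^2\le k^{-1}.
\]
So the integral has modulus at least $\frac18$, and $g$ is a probability density.
\end{proof}

\section{Large coefficients in arithmetic progressions}\label{sect:AP}

\subsection{Primes in short intervals}
We use a theorem of Gallagher~\cite[Theorem~7]{Gal}. It states that there are absolute constants $a_0,b_0>0$ such that, for $\exp\sqrt{\log X}\le Q\le X^{b_0}$ and $X/Q\le H\le X$,
\begin{equation}\label{eq:Gal}
\sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi\bmod q}\
\Bigl|\sum_{X<p\le X+H}\chi(p)\log p-H\,{\bf1}_{q=1}\Bigr|
\lesssim H\exp\Bigl(-a_0\frac{\log X}{\log Q}\Bigr).
\end{equation}
The starred sum runs over primitive characters, with at most one exceptional character left out. The latter depends only on $Q$, and its conductor exceeds~$1$. As in Maier~\cite{Maier}, we choose our moduli so as to avoid it.

\begin{lemma}\label{lem:primes}
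There is an absolute constant $b\in(0,\frac1{10}]$ with the following property. For every large $X$ there is a prime $p^*(X)$ such that, if $M\le X^b$, $p^*(X)\nmid M$ and $\gcd(a,M)=1$, then the interval $(X,X+X^{1-b}]$ contains at least
\[
\frac{X^{1-b}}{2M\log(2X)}
\]
primes $p\equiv a\pmod M$.
\end{lemma}

\begin{proof}
Take $Q=X^b$ and $H=X^{1-b}$, with $b\le\min(b_0,\frac1{10})$ so small that the sum in~\eqref{eq:Gal} is at most $H/2$. Let $p^*(X)$ be a prime factor of the exceptional conductor, or any prime if there is no exceptional character.

The characters modulo $M$ are induced by distinct primitive characters which occur in~\eqref{eq:Gal}, and no prime $p>X$ divides $M$. By orthogonality, the sum of $\log p$ over the primes in question is at least $H/(2\phi(M))$, where $\phi$ is Euler's function.
\end{proof}

From now on, $b$ is the constant of this lemma.

\subsection{Divisors of the neighbours}

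\begin{lemma}\label{lem:div}
Let $H\ge2Mk^{1/4}$, and let $\mathcal S$ be the set of integers of $(X,X+H]$ in a fixed residue class modulo $M$. Let $G(s)=\alpha s$ or $G(s)=\alpha s^2$, where $\alpha$ is a positive integer. If $j\ne0$ and $1\le G(s)+j\le3k$ on $\mathcal S$, then
\[
\sum_{s\in\mathcal S}\tau_M(G(s)+j)\lesssim\frac HM\,\tau(|j|)^9\,\ell^{256}.
\]
\end{lemma}

The argument is standard, and we give it in the Appendix.

\subsection{Choosing the central coefficient}

\begin{proposition}\label{prop:center}
Let $k^{9/10}\le N\le k$ and $1\le J\le k^{1/2}$, let $m\le k^{1/10}$ be a positive integer, and put $X=\sqrt{N/m}$. Suppose that
\[
M\le k^{b/4},\qquad p^*(X)\nmid M,\qquad\gcd(a,M)=1.
\]
Then there is an integer $n\in[N,N(1+k^{-b/3})]$ such that
\begin{itemize}
\item[{\rm(a)}] $n\equiv ma^2\pmod M$;
\item[{\rm(b)}] $|\lambda(n)|\ge\frac14|\lambda(m)|$;
\item[{\rm(c)}] $\displaystyle\sum_{0<|j|\le J}\tau_M(n+j)\le J\ell^{800}$.
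\end{itemize}
\end{proposition}

\begin{proof}
We have $k^{2/5}\le X\le k^{1/2}$, whence $M\le X^b$ and $m<X$. Put $H=X^{1-b}$, so that $H\ge k^{9/25}\ge2Mk^{1/4}$. Let $\mathcal S$ be the set of integers $s\in(X,X+H]$ with $s\equiv a\pmod M$, and let $\mathcal P$ be the set of primes in $\mathcal S$. By Lemma~\ref{lem:primes}, $\#\mathcal P\ge H/(2M\ell)$. No prime of $\mathcal P$ divides $m$.

\smallskip\noindent
{\em Case 1: at least half of the primes $p\in\mathcal P$ have $|\lambda(p)|<\frac12$.}
Let $\mathcal P'$ be the set of these primes, and let $G(s)=ms^2$. By~\eqref{eq:Hecke}, $|\lambda(p^2)|\ge\frac34$ for $p\in\mathcal P'$.

\smallskip\noindent
{\em Case 2: more than half of the primes $p\in\mathcal P$ have $|\lambda(p)|\ge\frac12$.}
Fix one such prime $p_0$, let $\mathcal P'$ be the set of the others, and let $G(s)=mp_0s$.

\smallskip
In both cases $\#\mathcal P'\gtrsim H/(M\ell)$, and $n=G(p)$ satisfies~(a) and~(b) for every $p\in\mathcal P'$. Furthermore, for all $s\in\mathcal S$,
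\[
N\le G(s)\le N(1+X^{-b})^2\le N(1+k^{-b/3}).
\]
In particular, $1\le G(s)+j\le3k$ for $|j|\le J$. We enlarge $\mathcal P'$ to $\mathcal S$ and apply Lemma~\ref{lem:div}:
\[
\frac1{\#\mathcal P'}\sum_{p\in\mathcal P'}\ \sum_{0<|j|\le J}\tau_M(G(p)+j)
\lesssim\ell^{257}\sum_{1\le j\le J}\tau(j)^9\lesssim J\ell^{257+511}.
\]
Hence~(c) holds for at least one $p\in\mathcal P'$.
\end{proof}

\section{Isolated coefficients}\label{sect:isol}

Set
\begin{equation}\label{eq:rho}
\rho_f=\min\Bigl\{\frac{C_0\,\ell_2^3}{\ell},\ \frac{\ell^{802}}{\Lambda_f}\Bigr\},
\end{equation}
where the absolute constant $C_0\ge1$ will be fixed in~\eqref{eq:modulus}. By Deligne's bound, $1\le\Lambda_f\le k^{o(1)}$, so that
\begin{equation}\label{eq:rho-low}
\rho_f\ge k^{-o(1)},
\end{equation}
uniformly in $f$.

\begin{proposition}\label{prop:isol}
For every $N\in[k^{9/10},k]$, the interval $[N,N(1+k^{-b/3})]$ contains a $\rho_f$-isolated integer.
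\end{proposition}

We write $\rho=\rho_f$ and use the parameters~\eqref{eq:param}. The proof splits according to which term gives the minimum in~\eqref{eq:rho}.

\subsection{Raising the center}
Suppose that $\rho=\ell^{802}/\Lambda_f$. Choose $m\le k^{1/10}$ with $|\lambda(m)|=\Lambda_f$, and apply Proposition~\ref{prop:center} with $M=1$. The resulting integer $n$ satisfies $|\lambda(n)|\ge\Lambda_f/4$. By Deligne's bound and~(c),
\[
\sum_{0<|j|\le J}|\lambda(n+j)|\le J\ell^{800}\le\frac{10\,\ell^{801}}{\rho}=\frac{10\Lambda_f}{\ell}\,.
\]
Since $\Lambda_f(\frac14-\frac{10}\ell)\ge\frac15$, the integer $n$ is $\rho$-isolated.

\subsection{Auxiliary primes}
In the rest of this section, $\rho=C_0\ell_2^3/\ell<\ell^{802}/\Lambda_f$. Then
\begin{equation}\label{eq:sizes}
\Lambda_f\le\ell^{803},\qquad L\le\ell,\qquad J\le\ell^2,\qquad2Lw\le\ell .
\end{equation}
We will need Linnik's theorem~\cite[Chapter~18]{IK}: for an absolute constant $B_0$, every reduced residue class modulo $q\ge2$ contains a prime $p\le q^{B_0}$. Put $B=5B_0$ and $p^*=p^*(\sqrt N)$.

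\begin{lemma}\label{lem:aux}
There are pairwise disjoint sets $S_j$, $0<|j|\le L$, each consisting of $w$ primes, such that every $p\in S_j$ has the following properties:
\begin{itemize}
\item[{\rm(i)}] $\ell^3<p\le\ell^B$ and $p\ne p^*$;
\item[{\rm(ii)}] $-j$ is a non-zero square modulo $p$;
\item[{\rm(iii)}] $|\lambda(p^{e_p})|\le\frac23$ for some $e_p\in\{1,2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a prime $p\le\ell^B$ heavy if $|\lambda(p)|\ge\frac54$. There are fewer than $\lceil4000\,\ell_2\rceil$ heavy primes. Indeed, a product $m$ of that many would satisfy
\[
m\le\exp\bigl(O(\ell_2^2)\bigr)\le k^{1/10},\qquad
|\lambda(m)|\ge(5/4)^{4000\,\ell_2}>\ell^{803},
\]
contrary to~\eqref{eq:sizes}.

A prime $p\le\ell^B$ which is not heavy has property~(iii). For if $\frac23<|\lambda(p)|<\frac54$, then $\lambda(p^2)=\lambda(p)^2-1$ lies between $-\frac59$ and $\frac9{16}$.

Fix a prime $q\in(3\ell^3,6\ell^3]$. We choose the elements of the sets $S_j$ one at a time; by~\eqref{eq:sizes}, there are at most $\ell$ steps. At each step, we forbid the primes up to $\ell^3$, the heavy primes, the prime $p^*$, and the primes already chosen. Fewer than $2\ell^3$ primes are forbidden, so some reduced class $a_1$ modulo $q$ contains none of them. To add an element to $S_j$, we take the least prime with
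\[
p\equiv a_1\pmod q,\qquad p\equiv1\pmod{8|j|}.
\]
The two moduli are coprime, and Linnik's theorem gives $p\le(48\ell^4)^{B_0}\le\ell^B$. This prime is not forbidden, so it is new and satisfies~(i) and~(iii). Property~(ii) follows from the second congruence by quadratic reciprocity.
\end{proof}

\subsection{Damping the neighbours}
Let
\[
M=\prod_{0<|j|\le L}\ \prod_{p\in S_j}p^3 .
\]
Then $p^*\nmid M$, and
\begin{equation}\label{eq:modulus}
\log M\le2Lw\cdot3B\ell_2=\frac{18Bw^2\ell_2}{\rho}\le\frac{18\cdot2001^2B}{C_0}\,\ell\le\frac b4\,\ell ,
\end{equation}
where we fix $C_0$ so large that the last inequality holds. By Lemma~\ref{lem:aux}(ii), Hensel's lemma and the Chinese remainder theorem, there is an integer $a$, coprime to $M$, such that
\[
a^2\equiv-j+p^{e_p}\pmod{p^3}\qquad\text{for all }0<|j|\le L,\ p\in S_j .
\]
We apply Proposition~\ref{prop:center} with $m=1$ and with these $M$ and $a$. It gives an integer $n\equiv a^2\pmod M$ in the required interval, with $|\lambda(n)|\ge\frac14$.

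Let $p\in S_j$. Then $n+j\equiv p^{e_p}\pmod{p^3}$, so $p^{e_p}$ is the exact power of $p$ which divides $n+j$. If $|i|\le J$ and $i\ne j$, then $n+i\equiv i-j\pmod p$ and $0<|i-j|\le2\ell^2<p$. Hence $p\nmid n+i$.

Consequently, for $0<|j|\le L$, the number $n+j$ is the product of $\prod_{p\in S_j}p^{e_p}$ and of an integer coprime to $M$. By multiplicativity, Lemma~\ref{lem:aux}(iii) and Deligne's bound,
\[
|\lambda(n+j)|\le(2/3)^w\,\tau_M(n+j).
\]
For $L<|j|\le J$, the number $n+j$ is coprime to $M$, and by~\eqref{eq:ghat},
\[
|\lambda(n+j)|\,|\widehat g(j)|\le3^{-w}\,\tau_M(n+j).
\]
Since $(2/3)^w\le\ell^{-810}$, property~(c) yields
\[
\sum_{0<|j|\le J}|\lambda(n+j)|\,|\widehat g(j)|\le\ell^{-810}\cdot J\ell^{800}\le\ell^{-8}.
\]
Thus $n$ is $\rho$-isolated. This completes the proof of Proposition~\ref{prop:isol}.\hfill$\Box$

\section{Back to the zeroes}\label{sect:end}

\subsection{Equidistribution in the strip}
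Put $c=b/4$.

\begin{theorem}\label{thm:main}
Let $k$ be sufficiently large, let $f$ be a Hecke cusp form of weight $k$, and let $\rho_f$ be given by~\eqref{eq:rho}. Then the zeroes of $f$ are $(\gamma,\rho_f)$-equidistributed in the strip $\{\frac12\le y\le k^c\}$.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:subh} with $\rho=\rho_f$ and $Y=k^c$. We have $\rho\le\frac1{50}$, and $k\rho^2\ge Y^2\log k$ by~\eqref{eq:rho-low}. The upper bound~\eqref{eq:upper} is Lemma~\ref{lem:upper}.

To verify~\eqref{eq:lower}, let $z_0=x_0+{\rm i}y_0$ with $\frac13\le y_0\le2k^c$. Then $N=\nu(y_0)$ lies in $[k^{9/10},k]$. By Proposition~\ref{prop:isol}, there is a $\rho$-isolated integer $n\in[N,N(1+k^{-b/3})]$. The height $y=\kappa/(2\pi n)=y_0N/n$ satisfies
\[
0\le y_0-y\le y_0k^{-b/3}\le2k^{-b/12}\le\rho/2,
\]
again by~\eqref{eq:rho-low}. Proposition~\ref{prop:filter} gives $|t|\le\rho/2$ with $|F(x_0+t+{\rm i}y)|\ge\frac18$. The point $x_0+t+{\rm i}y$ lies in $D(z_0,\rho)$, and $\log\frac18>-3$.
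\end{proof}

This contains Theorem~\ref{thm:main}a, because increasing $\rho$ only weakens the conclusion.

\subsection{Disks, Siegel sets and multiplicities}
We first bound the number of zeroes above the strip.

\begin{lemma}\label{lem:cusp}
We have $n_f\bigl(\{0\le x<1,\ y>k^c\}\bigr)\lesssim k^{1-c}$.
\end{lemma}

\begin{proof}
Put $Y=k^c$, and let $Z(t)=1+n_f(\{0\le x<1,\ y>t\})$; the first term accounts for the simple zero at the cusp. By Jensen's formula in the variable $e(z)$, the function $t\mapsto\int_0^1\log|f(x+{\rm i}t)|\,\dd x$ is convex, and its derivative is $-2\pi Z(t)$ almost everywhere. The derivative of $\log\mu(t)$ is $-2\pi\nu(t)$.

Let $h$ be a smooth probability density supported in $[Y/2,Y]$, with $|h'|\lesssim Y^{-2}$. Since $Z$ does not increase, integration by parts gives
\[
Z(Y)\le\int Zh=\int\nu h+\frac1{2\pi}\int_{Y/2}^Y\int_0^1u(x+{\rm i}t)\,h'(t)\,\dd x\,\dd t .
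\]
The first term on the right is $O(k/Y)$. The assumptions of Lemma~\ref{lem:L1} were verified in the proof of Theorem~\ref{thm:main}, and so the second term is $O(\rho_f^2\,k/Y^3)$.
\end{proof}

\begin{theorem}\label{thm:cor}
Assertions {\rm(i)--(iv)} of Theorem~\ref{thm:cor}a hold with $\rho=\rho_f$.
\end{theorem}

\begin{proof}
(i) The disk $\mathcal B$ lies in $\{\frac12\le y\le k^c\}$. It is a Euclidean disk of radius $y_0\sinh r$. The set $(\partial\mathcal B)_{+2\rho}$ has Euclidean area $O(\rho(ry_0+\rho))$, and $y\simeq y_0$ on it. It remains to apply Theorem~\ref{thm:main}.

\smallskip
(ii) Apply Theorem~\ref{thm:main} to $K=I\times[Y,k^c]$. Here $\gamma((\partial K)_{+2\rho})\lesssim k\rho/Y$. By Lemma~\ref{lem:cusp}, the part of the half-strip above height $k^c$ has $n_f$-measure $O(k^{1-c})$, and the same is true of its $\gamma$-measure. By~\eqref{eq:rho-low}, $k^{1-c}\le k^{1-c/2}/Y\lesssim k\rho/Y$.

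\smallskip
(iii) For large $k$, the support of $\varphi$ lies below height $k^c$, and Lemma~\ref{lem:L1} gives
\[
\Bigl|\int\varphi\,\dd(n_f-\gamma)\Bigr|\le\|\Delta\varphi\|_\infty\int_{\supp\varphi}|u|\,\dd A
\lesssim\rho^2\,\|\Delta\varphi\|_\infty\,\gamma\bigl((\supp\varphi)_{+\rho}\bigr).
\]

(iv) By modularity, we may assume that the zero $z_0$ has height at least $\sqrt3/2$. If $\im z_0\le k^c$, then Theorem~\ref{thm:main} with $K=\{z_0\}$ bounds the multiplicity by $O(\gamma(D(z_0,2\rho)))=O(k\rho^2)$. Otherwise, Lemma~\ref{lem:cusp} bounds it by $O(k^{1-c})$, which is $O(k\rho^2)$ by~\eqref{eq:rho-low}.
\end{proof}

If $\Lambda_f\ge\ell^{803}$, then $\rho_f=\ell^{802}/\Lambda_f$, which gives Theorem~\ref{thm:main}b.

\section*{Appendix: Proof of Lemma~\ref{lem:div}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

We start with an inequality of the type introduced by van der Corput and Landreau~\cite{Lan}:
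\begin{equation}\label{eq:Lan}
\tau(n)\le8\sum_{d\mid n,\ d\le n^{1/4}}\tau(d)^7 .
\end{equation}
To see it, note that at most three prime factors of $n$, counted with multiplicity, exceed $n^{1/4}$. Write the remaining part of $n$ as a product of as few factors $d\le n^{1/4}$ as possible. The product of any two of these factors exceeds $n^{1/4}$, so there are at most seven of them. Now~\eqref{eq:Lan} follows from $\tau(d_1d_2)\le\tau(d_1)\tau(d_2)$.

\medskip
Next, let $R(d)$ be the number of classes $s$ modulo $d$ with $d\mid G(s)+j$. We claim that
\begin{equation}\label{eq:roots}
R(d)\le2\,\tau(d)\gcd(d,j).
\end{equation}
Since $R$ is multiplicative, it suffices to show that $R(p^e)\le2p^\beta$ for odd $p$, and that $R(2^e)\le4\cdot2^\beta$, where $p^\beta=\gcd(p^e,j)$. This is trivial if $\beta=e$, so let $\beta<e$. For every solution $s$, the number $G(s)$ is then exactly divisible by $p^\beta$.

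In the linear case, if there is a solution, their number is $\gcd(\alpha,p^e)\le p^\beta$. In the quadratic case, the exact power $p^t$ dividing $s$ is determined by $\alpha$ and $\beta$, and $t\le\beta$. Write $s=p^ts'$, where $s'$ is a unit modulo $p^{e-t}$. The congruence prescribes $(s')^2$ modulo $p^{e-\beta}$. This leaves at most two classes of $s'$ modulo $p^{e-\beta}$, or four if $p=2$, and each of them lifts to $p^{\beta-t}$ classes modulo $p^{e-t}$. This proves~\eqref{eq:roots}.

\medskip
We apply~\eqref{eq:Lan} to the largest divisor of $G(s)+j$ which is coprime to $M$. Only divisors $d\le2k^{1/4}$ with $\gcd(d,M)=1$ occur. For these, $dM\le H$, so the number of $s\in\mathcal S$ with $d\mid G(s)+j$ is at most $2R(d)H/(dM)$. Hence
\[
\sum_{s\in\mathcal S}\tau_M(G(s)+j)\lesssim\frac HM\sum_{d\le k}\frac{\tau(d)^8\gcd(d,j)}d
\le\frac HM\sum_{d_1\mid j}\tau(d_1)^8\sum_{d_2\le k}\frac{\tau(d_2)^8}{d_2}\,.
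\]
The sum over $d_1$ is at most $\tau(|j|)^9$, and the sum over $d_2$ is $O(\ell^{256})$.\hfill$\Box$

\end{document}
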